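\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\parskip=\medskipamount

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{introdefn}{Definition}
\newtheorem*{introprob}{Problem}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
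\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\uZ}{\mathsf{Z}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Igusa zeta functions of prehomogeneous spaces]{The Igusa zeta functions of prehomogeneous vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the Igusa zeta function of the relative invariants of any split reductive prehomogeneous vector space as an alternating sum over the cells of a Weyl chamber. The sum depends only on the roots, the weights and the characters of the invariants. It follows that these zeta functions are universal: one rational function of $q$ and $q^{-s}$ computes them for all local fields outside an explicit finite set of residue characteristics. The same formula holds for the unstable locus of an arbitrary representation, and for quivers no prime is excluded.
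\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{introsec}

The Igusa zeta function of a polynomial counts its zeros modulo all powers of a prime. Many of the known examples come from prehomogeneous vector spaces, and they were computed one family at a time. This section recalls the pattern found in those computations and explains how an inversion formula, familiar from Hall algebras, accounts for it.

\subsection{Igusa zeta functions}
Let $K$ be a non-archimedean local field with ring of integers $\cO$ and residue field $\FF_q$ of characteristic $p$. The zeta function of $f\in\ZZ[x_1,\ldots,x_n]$ is
$$Z_K(f;s)=\int_{\cO^n}|f(x)|^s\,dx,$$
where $\cO^n$ has volume one. Igusa proved that it is a rational function of $q^{-s}$ when $K$ has characteristic zero \cite{Igu00}. For almost all $p$, Denef expressed it in terms of the numbers of $\FF_q$-points on the strata of a resolution of singularities \cite{Den87}. These numbers need not be polynomial in $q$, as the cone over an elliptic curve shows. Igusa singled out the following property \cite{Igu89}.

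\begin{introdefn}
The zeta function of $f$ is {\em universal} when there is a rational function $\uZ(q,z)$ such that $Z_K(f;s)=\uZ(q,q^{-s})$ for all $K$ outside finitely many residue characteristics.
\end{introdefn}

\subsection{Prehomogeneous vector spaces}
A representation $V$ of a connected reductive group $G$ is {\em prehomogeneous} when it has a dense orbit. A {\em relative invariant} is a nonzero polynomial satisfying $f(gx)=\chi(g)f(x)$ for a character $\chi$. Sato and Kimura sorted the irreducible regular spaces, up to castling, into twenty-nine types \cite{SK}. Igusa and others computed the zeta functions for most of the split types, and found them to be universal. They also found a symmetry under $(q,z)\mapsto(q^{-1},z^{-1})$, which Denef and Meuser later derived from universality \cite{DM}. See \cite{Den91,Igu00} for accounts of this work, which leaves the following question.

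\begin{introprob}
Is the zeta function of every split reductive prehomogeneous vector space universal, and is there one formula which computes all of them?
\end{introprob}

To our knowledge this has remained open even within the Sato--Kimura list. For instance, we know of no formula or proof of universality for the invariant of degree $40$ on $\CC^4\otimes\Lambda^2\CC^5$, the space which parametrizes quintic rings \cite{Bha}.

Some general methods are available when arcs fall into manageable orbits. The Cartan decomposition handles integrals over a reductive group \cite{Igu89,dSL}. Smith normal forms handle determinantal ideals \cite{Doc}, and a similar stratification was recently used for a product of two matrices \cite{Arcs}. Our method requires no classification of orbits, over $\cO$ or over a field.

\subsection{Hall algebras and buildings}\label{ideasec}
In the Hall algebra of a quiver, the characteristic function of the semistable locus is an alternating sum over flags of subrepresentations. Every term counts the points of a vector space over a flag variety, so the semistable points are counted by a polynomial in $q$ \cite{Rei}. We use an identity of this kind over $\cO$. Flags are replaced by the cells of the Bruhat--Tits building, each of which determines a lattice in $V(K)$. The cells whose lattices contain a vector $x$ form a convex set. An alternating sum therefore detects whether this set is empty, and every term integrates to a power of $q$.

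Both halves of this argument have precedents. Euler characteristics of fixed sets in a building were used by Kottwitz \cite{Kot}. The closest earlier work that we know is by Bezrukavnikov, Kazhdan and Varshavsky \cite{BKV}, who study alternating sums of Moy--Prasad subgroups and lattices \cite{MP} over a subdivided building. The relation between optimal lattices and semistable reductions appears in various forms in \cite{Bur,Kol,AD,RY,SW}. What we add is a form of this relation for any representation, with explicit control of the primes, and its combination with the alternating sum to compute zeta functions.

\subsection{Statements of results}
Let $G$ be split over $\ZZ$ with positive roots $\Phi^+$, and let $\Omega$ be the multiset of weights of $V$. A prime $p$ is {\em admissible} when the quotient of the character lattice by the span of any set of weights has no $p$-torsion. All but finitely many primes are admissible.

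The dominant chamber $\fa^+$ is cut into bounded cells $\sigma$ by the integral level sets of finitely many characters, see Def. \ref{celldef}. For $y\in\sigma$, set
$$\kappa(\sigma)=\sum_{\omega\in\Omega}\max(0,\ceil{\omega(y)})-\sum_{\alpha\in\Phi^+}\ceil{\alpha(y)}
\quad\text{ and }\quad P_\sigma(q)=\sum_{w\in W^\sigma}q^{-\ell(w)},$$
where $W^\sigma$ consists of the shortest coset representatives for the stabilizer of $y$ in the Weyl group. An explicit piecewise linear function $h$ is used to regularize the sum below, see Def. \ref{heightdef}.

\begin{introthm}{(\ref{mainthm})}
Suppose that $V$ is prehomogeneous, with basic relative invariants $f_1,\ldots,f_l$, taken primitive in $\ZZ[V]$, and characters $\chi_1,\ldots,\chi_l$. The series
$$F=\sum_{\substack{\sigma\subset\fa^+\\ \chi_1,\ldots,\chi_l\geq 0\text{ on }\sigma}}(-1)^{\dim\sigma}P_\sigma(q)\,q^{-\kappa(\sigma)}\,u^{\ceil{h(\sigma)}}\prod_{j=1}^l z_j^{\floor{\chi_j(\sigma)}}$$
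is a rational function without a pole along $u=1$. Its value $\uZ(q,z)$ at $u=1$ satisfies
$$\int_{V(\cO)}\prod_{j=1}^l|f_j(x)|^{s_j}\,dx=\uZ(q,q^{-s_1},\ldots,q^{-s_l})$$
for every non-archimedean local field of admissible residue characteristic.
\end{introthm}

This answers both parts of the problem. No irreducibility or regularity is assumed, and $K$ may have positive characteristic. The function $\uZ$ is obtained by summing finitely many explicit geometric series, whose denominators give a list of candidate poles, see Cor. \ref{polecor}.

\begin{introcor}{(\ref{phvcor})}
The zeta function of every relative invariant $f$ of a split reductive prehomogeneous vector space is universal, and $\uZ(q^{-1},z^{-1})=z^{\deg f}\,\uZ(q,z)$. For the invariant of degree $40$, the formula holds whenever $p\geq 7$.
\end{introcor}

A dense orbit is not needed in the proof. The theorem holds for any representation, when $f$ is replaced by semi-invariants of one weight which cut out the unstable locus.

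\begin{introcor}{(\ref{quivercor})}
For any quiver, dimension vector and character with nonempty semistable locus, the unstable locus, defined by the semi-invariants of a sufficiently divisible weight, has a universal zeta function. So does the ideal of entries of a product of any number of generic matrices. No prime is excluded in either case.
\end{introcor}

Some primes must be excluded in general, see Example \ref{quadex}. We do not treat zeta functions twisted by a character of $\cO^\times$. We also do not expand the formula for the invariant of degree $40$, which is a large finite computation in rank eight.

\subsection{Organization}
Section \ref{invsec} introduces systems of semi-invariants and proves a lemma on instability over the residue field. Section \ref{buildsec} recalls the building and establishes the alternating sum. Section \ref{redsec} shows that the valuations of semi-invariants can be read from the building. These results are combined in Section \ref{zetasec}. Section \ref{exsec} contains consequences and examples.

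\section{Semi-invariants}\label{invsec}

In this section we describe the ideals to which the main theorem applies and the primes at which it holds.

\begin{notation}
Throughout, $G$ is a split connected reductive group scheme over $\ZZ$ with split maximal torus $T$. The character and cocharacter lattices of $T$ are $X^*$ and $X_*$, the roots are $\Phi\supset\Phi^+$, the Weyl group is $W$ and the root subgroups are $u_\alpha:\mathbb{G}_a\to G$. A {\em representation} is a free $\ZZ$-module of finite rank with an action of $G$. We fix a representation $V=\bigoplus_\omega V_\omega$, with multiset of weights $\Omega$, and write $x_\omega$ for the components of a vector. Every complex representation of a connected reductive group has such a model.

The local field $K$ has uniformizer $\varpi$, valuation $\ord$ and residue field $k=\FF_q$. For a vector, $\ord$ is the least valuation of a coordinate. Volume on $V(K)$ is normalized by $\vol V(\cO)=1$.
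\end{notation}

\subsection{Systems of semi-invariants}
For a character $\chi$ of $G$, let $R_\chi\subset\ZZ[V]$ be the group of polynomials satisfying $f(gx)=\chi(g)f(x)$. This subgroup is saturated, and $R_\chi\otimes\CC$ is the corresponding space for $G_\CC$. A point of $V$ over an algebraically closed field is {\em $\chi$-unstable} when every semi-invariant over that field of weight $n\chi$, $n>0$, vanishes on it.

\begin{defn}\label{systemdef}
A {\em system} consists of characters $\chi_1,\ldots,\chi_l$ and finite sets $S_j\subset R_{\chi_j}$ with the two properties below, where $\chi=\chi_1+\cdots+\chi_l$.
\begin{enumerate}
\item Each $S_j$ contains a primitive polynomial.
\item In every positive characteristic, a geometric point at which all products $f_1\cdots f_l$, $f_j\in S_j$, vanish is $\chi$-unstable.
\end{enumerate}
For $x\in V(K)$, set $v_j(x)=\min_{f\in S_j}\ord f(x)$. The {\em zeta function} of the system is
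$$Z_K(z)=\int_{V(\cO)}z_1^{v_1(x)}\cdots z_l^{v_l(x)}\,dx,\qquad |z_j|<1.$$
\end{defn}

By (1), each $v_j$ is finite outside a set of volume zero. Examples come from the following form of geometric reductivity. It is the result of \cite{Ses,FvdK} applied to the sum of $V$ and the line of weight $-\chi$.

\begin{thm}[\cite{Ses,FvdK}]\label{sesthm}
The ring $\bigoplus_{n\geq 0}R_{n\chi}$ is finitely generated. A geometric point of any characteristic is $\chi$-unstable if and only if every element of $R_{n\chi}$, for every $n>0$, vanishes on it.
\end{thm}

\begin{example}\label{phvex}
Suppose that $V_\CC$ is prehomogeneous. A relative invariant is then determined up to a scalar by its character, and it is a monomial in the irreducible ones $f_1,\ldots,f_l$, which are called {\em basic} \cite[\S 4]{SK}. We may therefore choose each $f_j$ to be primitive in $\ZZ[V]$. By Gauss's lemma, $R_{n\chi}=\ZZ\,(f_1\cdots f_l)^n$. So the sets $S_j=\{f_j\}$ form a system by Thm. \ref{sesthm}.
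\end{example}

\begin{example}\label{gitex}
Let $V$ be arbitrary and suppose that $R_{n\chi}\neq0$ for some $n>0$. After replacing $\chi$ by a sufficiently divisible multiple, the ring in Thm. \ref{sesthm} is generated by $R_\chi$ over $R_0$. Generators of the $R_0$-module $R_\chi$, together with one primitive element, then form a system with $l=1$. Taking $G\times\Gm$ in place of $G$, and a power of the scaling character for $\chi$, gives the null cone of $V$.
\end{example}

\subsection{Admissible primes}

\begin{defn}\label{admdef}
Let $e$ be the least common multiple of the orders of the torsion subgroups of $X^*/\ZZ\Sigma$, as $\Sigma$ runs over the sets of weights of $V$. A prime is {\em admissible} when it does not divide $e$.
\end{defn}

This number controls the denominators in the linear programs of Section \ref{redsec}.

\begin{lemma}\label{denomlem}
If a system of equations $\omega(y)=n_\omega$, with $\omega\in\Sigma\subset\Omega$ and $n_\omega\in\ZZ$, has a solution in $X_*\otimes\RR$, then it has one in $\frac1eX_*$.
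\end{lemma}
\begin{proof}
A solution takes integer values on $\ZZ\Sigma$. So it takes values in $\frac1e\ZZ$ on the saturation of $\ZZ\Sigma$, which is a direct summand of $X^*$. Extend this restriction by zero on a complement.
\end{proof}

\subsection{Instability over the residue field}
The next lemma finds a destabilizing cocharacter inside a prescribed subgroup. This is the only place where admissibility is used.

\begin{notation}
For $\lambda\in X_*$, let $H_\lambda\subset G_k$ be the subgroup generated by $T$ and the root subgroups for which $e$ divides $\alpha(\lambda)$. It is a split connected reductive group.
\end{notation}

\begin{lemma}\label{kempflem}
Suppose that $p$ is admissible and $\lambda\in X_*$. Let $x\in V(k)$ be $\chi$-unstable, with $x_\omega=0$ unless $e$ divides $\omega(\lambda)$. Then there are $b\in H_\lambda(k)$ and $\nu\in X_*$ such that
$$\chi(\nu)>0\quad\text{ and }\quad \omega(\nu)\leq 0\ \text{ whenever }(bx)_\omega\neq0.$$
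\end{lemma}
\begin{proof}
Work over $\bar k$, and let $L$ be the line of weight $-\chi$. The orbit closure of $(x,1)\in V\oplus L$ meets $V\times\{0\}$. Otherwise some invariant would vanish on $V\times\{0\}$ and not at $(x,1)$, and one of its coefficients would be a semi-invariant of weight $n\chi$, $n>0$, not vanishing at $x$.

Fix a $W$-invariant integral positive definite form on $X_*$. It defines a length on the cocharacters of $G$ which is invariant under conjugation and under the Galois group. Among the nontrivial cocharacters $\nu$ for which $\lim_{t\to0}\nu(t)^{-1}x$ exists, let $\Lambda$ be the set of indivisible ones which maximize $\chi(\nu)/\|\nu\|$. We apply Kempf's theorem \cite[Thm. 3.4]{Kem} to $(x,1)$ and $V\times\{0\}$. It states that the maximum is attained and positive, that the inverses of the elements of $\Lambda$ all define the same parabolic subgroup $P$, and that every maximal torus of $P$ contains exactly one element of $\Lambda$.

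By its definition, $\Lambda$ is stable under the Galois group and under the stabilizer of $x$. In particular, $P$ is defined over $k$. Since $p\nmid e$, there is a primitive $e$th root of unity $\zeta\in\bar k$. The semisimple element $\theta=\lambda(\zeta)$ fixes $x$, so it normalizes $P$ and hence lies in $P$. The identity component of its centralizer in $G$ is $H_\lambda$.

The cyclic group generated by $\theta$ is Galois stable. So the connected centralizer of $\theta$ in $P$ is defined over $k$, and it has a maximal torus $T'$ defined over $k$. As $\theta$ lies in some maximal torus of $P$, the torus $T'$ is maximal in $P$. The unique element $\nu'\in\Lambda$ contained in $T'$ is Galois invariant. Thus $\nu'$ is a cocharacter of $H_\lambda$ defined over $k$. Maximal split tori are conjugate over $k$, so $\nu=b\nu'b^{-1}$ lies in $X_*$ for some $b\in H_\lambda(k)$. The limit of $\nu(t)^{-1}bx$ exists and $\chi(\nu)>0$, which is the claim.
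\end{proof}

\section{The building}\label{buildsec}

We first recall the facts that we need from \cite{BT,Tits}. Each vector then determines a convex subset of the building. The section ends with Prop. \ref{countprop}, which computes the volume of the set of vectors whose convex set meets a given region.

\subsection{Apartments and orbits}
Set $\fa=X_*\otimes\RR$, with origin $o$ and closed dominant chamber $\fa^+$. The normalizer $N(K)$ of $T$ acts on $\fa$. Our convention is that $N(\cO)$ acts through $W$ and that $\lambda(\varpi)$ acts as translation by $\lambda$. For $y\in\fa$, let $G_y$ be generated by $T(\cO)$ and the elements $u_\alpha(c)$ with $\ord c\geq\alpha(y)$.

The {\em extended building} $\cB$ is a $G(K)$-set containing $\fa$, and it is the union of the {\em apartments} $g\fa$. For $y,y'\in\fa$, one has $gy=y'$ if and only if $g\in nG_y$ for some $n\in N(K)$ with $ny=y'$. A character of $G$ extends to $\cB$ by $\chi(gy)=\chi(y)+\ord\chi(g)$, and it is affine on apartments. We use the following standard properties.

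\begin{description}
\item[(B1)] Any two points lie in an apartment, and the segment between them does not depend on the apartment. Nonempty convex subsets of $\cB$ are contractible.
\item[(B2)] Each $G(\cO)$-orbit meets $\fa^+$ in exactly one point $y$. The stabilizer of $y$ in $G(\cO)$ is generated by $T(\cO)$ and the elements $u_\alpha(c)$ with $\ord c\geq\max(0,\alpha(y))$.
\end{description}

The stabilizer in (B2) reduces modulo $\varpi$ to the parabolic subgroup with roots $\{\alpha:\alpha(y)\leq0\}$. By the Iwahori factorization, its intersection with the first congruence subgroup has index $\prod_{\alpha(y)>0}q^{\ceil{\alpha(y)}-1}$ in that subgroup. Counting the points of the partial flag variety gives
\begin{equation}\label{orbiteq}
|G(\cO)y|=P_y(q)\prod_{\alpha\in\Phi^+}q^{\ceil{\alpha(y)}},\qquad P_y(q)=\sum_{w\in W^y}q^{-\ell(w)}.
\end{equation}
Here $W^y$ is the set of shortest coset representatives for the stabilizer of $y$ in $W$.

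\subsection{Lattices and convex sets}

\begin{defn}\label{latticedef}
For a representation $E$ and $y\in\fa$, set
$$E_y=\{x\in E(K):\ord x_\omega\geq\omega(y)\text{ for all weights }\omega\},$$
and put $E_{gy}=gE_y$ for $g\in G(K)$. For $x\in E(K)$, set
$$C_x=\{y\in\cB: x\in E_y\}.$$
\end{defn}

These lattices are well defined. Indeed, $u_\alpha(c)$ sends $E_\omega(\cO)$ into $\sum_{i\geq0}c^iE_{\omega+i\alpha}(\cO)$, so $G_y$ preserves $E_y$. Also $nE_y=E_{ny}$ for $n\in N(K)$. Note that $C_{gx}=gC_x$, and that $o\in C_x$ exactly when $x\in E(\cO)$.

\begin{lemma}\label{convexlem}
The set $C_x$ is convex.
\end{lemma}
\begin{proof}
Its intersection with $g\fa$ is the translate by $g$ of the polyhedron
\begin{equation}\label{polyeq}
\{y\in\fa:\omega(y)\leq\ord(g^{-1}x)_\omega\text{ for all }\omega\}.
\end{equation}
Now apply (B1).
\end{proof}

The sets $C_x$ may be unbounded. We truncate them using an auxiliary representation, which makes the convexity of the truncation automatic.

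\begin{defn}\label{heightdef}
Choose a basis $\eta_1,\ldots,\eta_r$ for the character group of $G$, and let $2\rho$ be the sum of the positive roots. Let $E$ be the tensor product of the Weyl module of highest weight $2\rho$ with the $r$ representations $\ZZ_{\eta_i}\oplus\ZZ_{-\eta_i}$. For $y\in\fa$, let $h(y)$ be the largest value at $y$ of a weight of $E$. This function is $W$-invariant, and
$$h(y)=2\rho(y)+\sum_{i=1}^r|\eta_i(y)|\quad\text{ for }y\in\fa^+.$$
For $R\in\NN$, set $B_R=\{y\in\cB:\varpi^RE(\cO)\subset E_y\}$.
\end{defn}

The set $B_R$ is stable under $G(\cO)$, and it is convex by Lemma \ref{convexlem}. It meets $\fa$ in the polytope $h\leq R$, which is compact because $h$ is positive away from $o$. By (B2), the sets $B_R$ exhaust $\cB$.

\subsection{Cells and the alternating sum}
Fix a system as in Def. \ref{systemdef}.

\begin{defn}\label{celldef}
Let $\Psi_0\subset X^*$ consist of the roots, the weights of $V$, the characters $\chi_j$ and the characters $\eta_i$. Let $\Psi$ be the union of $\Psi_0$ and the weights of $E$. A {\em cell of $\fa$} is a relatively open face of the arrangement of hyperplanes $\psi=n$, where $0\neq\psi\in\Psi$ and $n\in\ZZ$. A {\em cell of $\cB$} is a translate of one of these by $G(K)$.
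\end{defn}

The cells are bounded since $\Psi$ spans $X^*\otimes\RR$. The group $N(K)$ permutes the cells of $\fa$, and $G_y$ depends only on the cell containing $y$. So the cells of $\cB$ are disjoint, and they form a polyhedral complex. Each of the sets $B_R$, $\{\chi_j\geq m\}$, $\{\chi_j=m\}$ and $C_x$, for $m\in\ZZ$ and $x\in V(K)$, is a subcomplex. By \eqref{orbiteq}, the complex $B_R$ is finite.

The lattice $V_y$ is constant on each cell. On a cell $\sigma\subset\fa^+$, so are $P_y$, $\ceil{h(y)}$, $\floor{\chi_j(y)}$ and
$$\kappa(y)=\sum_{\omega\in\Omega}\max(0,\ceil{\omega(y)})-\sum_{\alpha\in\Phi^+}\ceil{\alpha(y)}.$$
We write $\sigma$ in place of $y$ for these constant values, and abbreviate
$$c_\sigma(q)=(-1)^{\dim\sigma}P_\sigma(q)\,q^{-\kappa(\sigma)}\in\ZZ[q^{\pm1}].$$

\begin{prop}\label{countprop}
If $Y\subset\cB$ is a finite convex subcomplex which is stable under $G(\cO)$, then
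$$\vol\{x\in V(\cO):C_x\cap Y\neq\emptyset\}=\sum_{\sigma\subset Y\cap\fa^+}c_\sigma(q).$$
\end{prop}
\begin{proof}
The finite complex $C_x\cap Y$ is convex, so it is empty or contractible. Its cells are the cells $\tau\subset Y$ with $x\in V_\tau$. Taking Euler characteristics gives
$$\sum_{\tau\subset Y}(-1)^{\dim\tau}\,\mathbf 1_{V_\tau}(x)=\begin{cases}1&\text{if }C_x\cap Y\neq\emptyset,\\0&\text{otherwise.}\end{cases}$$
Integrate this over $V(\cO)$. The volume of $V(\cO)\cap V_\tau$ depends only on the $G(\cO)$-orbit of $\tau$. By (B2), each orbit contains exactly one cell $\sigma\subset\fa^+$, and the size of the orbit is given by \eqref{orbiteq}. Finally,
$$\vol\big(V(\cO)\cap V_\sigma\big)=\prod_{\omega\in\Omega}q^{-\max(0,\ceil{\omega(\sigma)})}.$$
So the orbit of $\sigma$ contributes $c_\sigma(q)$.
\end{proof}

\section{Valuations of semi-invariants}\label{redsec}

The purpose of this section is to show that $v_j(x)$ is the maximum of $\chi_j$ on $C_x$, and that one point attains all of these maxima. One inequality holds for every prime.

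\begin{lemma}\label{easylem}
If $x\in V(K)$ and $y\in C_x$, then $\chi_j(y)\leq v_j(x)$.
\end{lemma}
\begin{proof}
Replacing $(x,y)$ by $(gx,gy)$ adds $\ord\chi_j(g)$ to both sides, so we may assume that $y\in\fa$. Write $f\in S_j$ in coordinates adapted to the weight spaces. In each monomial of $f$, the weights of the variables add up to $\chi_j$. Hence each monomial has valuation at least $\chi_j(y)$ at $x$.
\end{proof}

\begin{thm}\label{redthm}
Suppose that $p$ is admissible. If $x\in V(\cO)$ and every $v_j(x)$ is finite, then there is a point $y\in C_x$ such that $\chi_j(y)=v_j(x)$ for all $j$.
\end{thm}

The proof has three steps. We first maximize $\chi=\sum_j\chi_j$ on $C_x$ and reduce $x$ at the maximizing point. The second step shows that this reduction is not unstable. The last step evaluates the semi-invariants.

\begin{proof}
{\it Step 1.} The set $C_x$ contains $o$, and $\chi$ is bounded above on it by Lemma \ref{easylem}. Suppose that $C_x$ meets an apartment $g\fa$. On the polyhedron \eqref{polyeq}, the linear function $\chi$ attains its maximum along a minimal face. Such a face is an affine subspace defined by equations $\omega(y)=n_\omega$ with $n_\omega\in\ZZ$. By Lemma \ref{denomlem}, it contains a point of $\frac1eX_*$.

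It follows that the maximum of $\chi$ on $C_x\cap g\fa$ lies in $\frac1e\ZZ$. These maxima are bounded above, so the largest of them exists. Thus $\chi$ attains its maximum on $C_x$ at a point $gy$ with $\lambda=ey\in X_*$. The conclusion of the theorem is invariant under $G(K)$. We replace $x$ by $g^{-1}x\in V(K)$, so that the maximum is attained at $y\in\fa$.

Let $K'=K(\pi)$ with $\pi^e=\varpi$. It has ring of integers $\cO'$ and residue field $k$, and we extend $\ord$ by $\ord\pi=1/e$. Since $x\in V_y$, the vector
$$x'=\lambda(\pi)^{-1}x$$
lies in $V(\cO')$. Let $\bar x\in V(k)$ be its reduction. Then $\bar x_\omega\neq0$ exactly when $\ord x_\omega=\omega(y)$. In that case $\omega(y)$ is an integer, so $e$ divides $\omega(\lambda)$.

{\it Step 2.} Suppose that $\bar x$ is $\chi$-unstable, and choose $b$ and $\nu$ as in Lemma \ref{kempflem}. The group $H_\lambda(k)$ is generated by $T(k)$ and the elements $u_\alpha(\bar c)$ with $\alpha(y)\in\ZZ$. For such a root and $c\in\cO$,
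$$\lambda(\pi)^{-1}\,u_\alpha\big(c\,\varpi^{\alpha(y)}\big)\,\lambda(\pi)=u_\alpha(c).$$
Lifting the generators one at a time gives an element $\tilde b\in G_y$ such that $\lambda(\pi)^{-1}\tilde b\lambda(\pi)$ lies in $G(\cO')$ and reduces to $b$. So $\lambda(\pi)^{-1}\tilde bx$ is integral and reduces to $b\bar x$.

For each weight $\omega$ there are now two possibilities. Either $\ord(\tilde bx)_\omega>\omega(y)$, or equality holds and $\omega(\nu)\leq0$. Therefore $\tilde bx\in V_{y+\epsilon\nu}$ for small $\epsilon>0$, which means that $\tilde b^{-1}(y+\epsilon\nu)\in C_x$. Since $\chi(\tilde b)$ is a unit, the value of $\chi$ at this point is $\chi(y)+\epsilon\chi(\nu)>\chi(y)$. This contradicts the choice of $y$.

{\it Step 3.} By Step 2 and Def. \ref{systemdef}(2), there are $f_j\in S_j$ with $f_j(\bar x)\neq0$ for all $j$. So $f_j(x')$ is a unit, and
$$f_j(x)=\pi^{\chi_j(\lambda)}f_j(x')$$
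has valuation $\chi_j(y)$. Hence $v_j(x)\leq\chi_j(y)$, and Lemma \ref{easylem} gives equality.
\end{proof}

\section{The zeta function}\label{zetasec}

In this section the alternating sums of Prop. \ref{countprop} are assembled into one series. We show that this series is rational, and then use Thm. \ref{redthm} to evaluate it at $u=1$.

\begin{notation}
Let $\fa^{++}$ be the cone in $\fa^+$ on which $\chi_1,\ldots,\chi_l\geq0$. The linear hyperplanes $\psi=0$, $0\neq\psi\in\Psi_0$, divide it into pointed cones. Let $\cR\subset X_*$ be the set of primitive generators of their rays. For $y\in\fa^{++}$, write $z^{[y]}=\prod_jz_j^{\floor{\chi_j(y)}}$.
\end{notation}

\begin{defn}\label{seriesdef}
The {\em chamber series} of a system is
$$F(q,u,z)=\sum_{\sigma\subset\fa^{++}}c_\sigma(q)\,u^{\ceil{h(\sigma)}}z^{[\sigma]}.$$
\end{defn}

Only finitely many cells contribute to each power of $u$, so $F$ lies in $\ZZ[q^{\pm1},z][[u]]$. Its definition does not involve a field.

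\subsection{Rationality}

\begin{lemma}\label{ratlem}
The product of $F$ with
$$D=\prod_{\lambda\in\cR}\big(1-q^{-\kappa(\lambda)}u^{h(\lambda)}z^{[\lambda]}\big)$$
lies in $\ZZ[q^{\pm1},u,z]$.
\end{lemma}
\begin{proof}
Translation by $X_*$ permutes the cells of $\fa$ freely, with finitely many orbits. Choose a point $y_i$ in one cell of each orbit. The cells of $\fa^{++}$ then correspond to the points of the sets $(y_i+X_*)\cap\fa^{++}$.

Triangulate the cones of $\fa^{++}$ without adding rays. Let $\tau$ be one of the resulting relatively open simplicial cones, with generators $\lambda_1,\ldots,\lambda_d\in\cR$. Every point of $(y_i+X_*)\cap\tau$ is uniquely of the form $y+\sum_an_a\lambda_a$, where $n_a\in\NN$ and $y$ belongs to the finite set
$$(y_i+X_*)\cap\Big\{\sum_at_a\lambda_a:0<t_a\leq1\Big\}.$$

Each element of $\Psi_0$ has constant sign on $\tau$, and $h$ is linear on the closure of $\tau$. So adding $\lambda_a$ to a point of $\tau$ increases $\kappa$, $\ceil h$ and $\floor{\chi_j}$ by $\kappa(\lambda_a)$, $h(\lambda_a)$ and $\chi_j(\lambda_a)$ respectively. It changes neither $P_y$ nor the dimension of the cell. The contribution of $y$ is therefore its own term in $F$ divided by
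$$\prod_{a=1}^d\big(1-q^{-\kappa(\lambda_a)}u^{h(\lambda_a)}z^{[\lambda_a]}\big).$$
These geometric series make sense because $h(\lambda_a)>0$. There are finitely many choices of $i$, $\tau$ and $y$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{mainthm}
For any system, the rational function $F$ has no pole along $u=1$. Set $\uZ(q,z)=F(q,1,z)$. Then
$$Z_K(z)=\uZ(q,z)$$
for every non-archimedean local field $K$ whose residue field $\FF_q$ has admissible characteristic. Moreover, the product
\begin{equation}\label{denomeq}
\uZ(q,z)\prod_\lambda\big(1-q^{-\kappa(\lambda)}z^{[\lambda]}\big)
\end{equation}
lies in $\QQ[q^{\pm1},z]$, where $\lambda$ runs over the elements of $\cR$ for which $\kappa(\lambda),\chi_1(\lambda),\ldots,\chi_l(\lambda)$ are not all zero.
\end{thm}

\begin{proof}
{\it Step 1.} Fix $K$ of admissible residue characteristic. For $m\in\NN^l$ and $R\in\NN$, let $Y_{m,R}$ be the part of $B_R$ on which $\chi_j\geq m_j$ for all $j$. This is a finite convex subcomplex, stable under $G(\cO)$. Set
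$$a_{m,R}=\vol\{x\in V(\cO):C_x\cap Y_{m,R}\neq\emptyset\},\qquad a_{m,-1}=0.$$
These numbers are nondecreasing in $R$. By Lemma \ref{easylem} and Thm. \ref{redthm}, they converge to
$$\mu_m=\vol\{x\in V(\cO):v_j(x)\geq m_j\text{ for all }j\}.$$
On the other hand, Prop. \ref{countprop} gives
$$A_m(u):=\sum_{\substack{\sigma\subset\fa^+\\ \chi_j\geq m_j\text{ on }\sigma\text{ for all }j}}c_\sigma(q)\,u^{\ceil{h(\sigma)}}=\sum_{R\geq0}(a_{m,R}-a_{m,R-1})\,u^R.$$
So the series $A_m(u)$ has nonnegative coefficients, and their sum is $\mu_m\leq1$.

{\it Step 2.} For $J\subset\{1,\ldots,l\}$, let $1_J\in\NN^l$ be its indicator vector. By inclusion and exclusion, the coefficient of $z^m$ in $F$ is
$$\sum_J(-1)^{|J|}A_{m+1_J}(u).$$
Hence, for this value of $q$, the power series $F$ in $u$ and $z$ converges absolutely when $|u|\leq1$ and $|z_j|<1$. At $u=1$ the coefficient of $z^m$ is $\sum_J(-1)^{|J|}\mu_{m+1_J}$. This is the volume of the set on which $v_j=m_j$ for all $j$. So the sum of the series at $u=1$ is $Z_K(z)$.

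{\it Step 3.} Treat $q$ as a variable again. The factors of $D$ omitted from \eqref{denomeq} have the form $1-u^{h(\lambda)}$. So $D=(1-u)^bD_1$, where $D_1(q,1,z)$ is a positive integer times the product over $\lambda$ in \eqref{denomeq}. In particular, $D_1(q,1,z)$ is a nonzero polynomial in $z$ for each real $q>1$.

By Step 2, $F$ is nonzero. Using Lemma \ref{ratlem}, write $DF=(1-u)^{b'}N_1$ with $N_1\in\ZZ[q^{\pm1},u,z]$ and $N_1(q,1,z)\neq0$. Since there are infinitely many admissible primes, we can choose one, $q$, and a point $z\in(0,1)^l$ such that neither $N_1$ nor $D_1$ vanishes at $(q,1,z)$. If $b'<b$, then $F$ is unbounded as $u$ increases to $1$. This contradicts Step 2 for $K=\QQ_q$.

Therefore $b'\geq b$, and $D_1F=N$ for some $N\in\ZZ[q^{\pm1},u,z]$. This proves the first and last assertions. For any $K$ of admissible residue characteristic, Step 2 allows us to evaluate this identity at $u=1$. The result is $D_1(q,1,z)Z_K(z)=N(q,1,z)$, which proves the remaining assertion.
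\end{proof}

\section{Consequences and examples}\label{exsec}

We first apply Thm. \ref{mainthm} to poles, jets, prehomogeneous vector spaces and quivers. The section closes with an evaluation for $GL_2$, which can be compared with direct counts.

\subsection{Poles and jets}
In this subsection $l=1$, $z=q^{-s}$ and $p$ is admissible.

\begin{cor}\label{polecor}
The real part of every pole of the zeta function, as a function of $s$, has the form
$$-\frac{1}{\chi(\lambda)}\Big(\sum_{\omega\in\Omega}\max(0,\omega(\lambda))-2\rho(\lambda)\Big)$$
for some $\lambda\in\cR$ with $\chi(\lambda)>0$.
\end{cor}
\begin{proof}
This is the denominator in \eqref{denomeq}.
\end{proof}

\begin{cor}
For each $m\geq1$, the number of common zeros of $S_1$ in $V(\cO/\varpi^m)$ is given by a polynomial in $q$ which does not depend on $K$.
\end{cor}
\begin{proof}
This number is $q^{m\dim V}\mu_m$. Expanding $\uZ$ in powers of $z$ shows that it is given by a rational function of $q$ without poles in $q>1$. A rational function over $\QQ$ which takes integer values at infinitely many integers is a polynomial.
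\end{proof}

\subsection{Prehomogeneous vector spaces and quivers}

\begin{cor}\label{phvcor}
Let $f\in\ZZ[V]$ be a primitive relative invariant of a split reductive prehomogeneous vector space.
\begin{enumerate}
\item The zeta function of $f$ is universal, and the formula holds at every admissible prime.
\item Its universal form satisfies $\uZ(q^{-1},z^{-1})=z^{\deg f}\,\uZ(q,z)$.
\item Suppose that $V$ is the degree one part of a $\ZZ$-graded split simple Lie algebra, and $G$ is the corresponding Levi subgroup of the adjoint group. Then every good prime for this Lie algebra is admissible.
\end{enumerate}
In particular, the formula holds for the invariant of degree $40$ on $\ZZ^4\otimes\Lambda^2\ZZ^5$ when $p\geq7$.
\end{cor}
\begin{proof}
Write $f=\pm\prod_jf_j^{n_j}$. For (1), apply Thm. \ref{mainthm} to Example \ref{phvex} and substitute $z_j=z^{n_j}$. When $n_j=0$ this is the limit $z_j\to1$, and it is simpler to use the system with $l=1$ and $S_1=\{f\}$. This is a system for any $f$, by the argument of Example \ref{phvex}.

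Relative invariants of a prehomogeneous vector space are homogeneous. Denef and Meuser proved that a universal zeta function of a homogeneous polynomial satisfies the equation in (2) \cite{DM}.

In (3), $X^*$ is the root lattice of the ambient Lie algebra and $\Omega$ consists of roots. The span of a set of roots is the span of a closed subsystem. The quotient of the root lattice by such a span has torsion only at bad primes \cite[I.4]{SS}. Finally, $\ZZ^4\otimes\Lambda^2\ZZ^5$ arises from the Levi subgroup of type $A_3\times A_4$ in $E_8$, and the bad primes of $E_8$ are $2$, $3$ and $5$.
\end{proof}

\begin{cor}\label{quivercor}
The formula of Thm. \ref{mainthm} holds over every non-archimedean local field for the following ideals.
\begin{enumerate}
\item The ideal of Example \ref{gitex}, where $V$ is the space of representations of a quiver with dimension vector $d$ and $G=\prod_iGL_{d_i}$.
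\item The ideal generated by the entries of $M_n\cdots M_1$, where $M_i$ is a generic $d_i\times d_{i-1}$ matrix and all $d_i\geq1$.
\end{enumerate}
\end{cor}
\begin{proof}
For (2), let $G=\Gm\times\prod_{0<i<n}GL_{d_i}$, where $\Gm$ scales $M_1$, and let $\chi$ be the projection to $\Gm$. The entries of the product are primitive elements of $R_\chi$. Suppose that the product vanishes at a geometric point. Let $\nu$ be the cocharacter which has weight $1$ in $\Gm$, weight $-1$ on each image of $M_i\cdots M_1$ for $0<i<n$, and weight $0$ on chosen complements. Every nonzero component of the point has $\nu$-weight at most zero, while $\chi(\nu)=1$. So the point is $\chi$-unstable, and the entries form a system.

In both cases $X^*$ has a basis in which each weight is zero, a basis vector up to sign, or a difference of two basis vectors. The quotient by any set of such vectors is free. Hence $e=1$.
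\end{proof}

\subsection{Representations of $GL_2$}
Let $G=GL_2$ and $l=1$, with $\chi$ a positive power of the determinant. Fix $m\geq0$. For $\delta\geq0$, write $\omega(\delta)$ for the value of a weight at the point $(y_1,y_2)$ with $\chi=m$ and $y_1-y_2=\delta$. Set
$$w(\delta)=\sum_{\omega\in\Omega}\max(0,\ceil{\omega(\delta)}).$$
Let $n(\delta)$ be the number of weights, with multiplicity, which are strictly decreasing in $\delta$ and satisfy $\omega(\delta)\in\NN$. This number is zero for all but finitely many $\delta$.

\begin{prop}\label{gl2prop}
If $p$ is admissible, then
$$\mu_m=q^{-w(0)}+(q+1)\sum_{\delta>0}q^{\ceil\delta-1-w(\delta)}\big(1-q^{-n(\delta)}\big).$$
\end{prop}
\begin{proof}
For $x\in V(\cO)$, the convex set $C_x$ contains $o$. So it meets $\{\chi\geq m\}$ if and only if it meets $\{\chi=m\}$. We may therefore compute $\mu_m$ by applying Prop. \ref{countprop} to $B_R\cap\{\chi=m\}$ and letting $R$ grow. This region meets $\fa^+$ in an interval starting at $\delta=0$, and that endpoint contributes $q^{-w(0)}$.

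Pair every other vertex $\delta$ with the edge ending at it. The vertex contributes $(q+1)q^{\ceil\delta-1-w(\delta)}$. On the edge, the value of $\kappa$ is larger by $n(\delta)$ and the sign is opposite.
\end{proof}

\begin{example}
For the discriminant of a binary cubic form, $\chi=\det^6$ and the admissible primes are those with $p\geq5$. The weights are $m/4+c\delta$ for $c=\pm\frac32,\pm\frac12$. When $m=1$ the nonzero terms occur at $\delta=\frac16,\frac12$, and when $m=2$ they occur at $\delta=\frac13,1$. This gives
$$\mu_1=q^{-1}+q^{-2}-q^{-3}\quad\text{ and }\quad\mu_2=2q^{-2}-q^{-4}.$$
These agree with the classical densities $(1-q^{-1})(1-q^{-2})$ and $(1-q^{-2})^2$ of forms whose discriminant is a unit and is squarefree, respectively.
\end{example}

\begin{example}\label{quadex}
For the discriminant $b^2-4ac$ of a binary quadratic form, $\chi=\det^2$ and the admissible primes are the odd ones. When $m=2$ the weights are $1+\delta$, $1$ and $1-\delta$, so
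$$\mu_2=q^{-2}+q^{-3}-q^{-4}.$$
At $q=2$ this expression equals $5/16$. Over $\ZZ_2$, however, the discriminant is divisible by $4$ exactly when $b$ is even, which has probability $1/2$. So the hypothesis on $p$ in Thm. \ref{mainthm} cannot be dropped.
\end{example}

\section*{Appendix: Glossary of notation}

\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$S_j$, $\chi_j$, $\chi$, $v_j$, $Z_K$ & Def. \ref{systemdef} & $h$, $\eta_i$, $B_R$ & Def. \ref{heightdef}\\
$e$, admissible & Def. \ref{admdef} & $\Psi_0$, $\Psi$, cell & Def. \ref{celldef}\\
$\cB$, $\fa$, $\fa^+$, $G_y$ & \S\ref{buildsec} & $\kappa$, $c_\sigma$ & after Def. \ref{celldef}\\
$P_y$ & Eqn. \eqref{orbiteq} & $\fa^{++}$, $\cR$, $z^{[y]}$ & \S\ref{zetasec}\\
$V_y$, $C_x$ & Def. \ref{latticedef} & $F$, $\uZ$ & Def. \ref{seriesdef}, Thm. \ref{mainthm}
\end{tabular}
\end{center}

\end{document}
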